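# Nehari's theorem on the infinite torus holds in the Schatten class $S_4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helson proved in 2006 that every Hilbert–Schmidt multiplicative Hankel matrix has a bounded symbol. Brevig and Perfekt asked for which Schatten classes $S_p$, $p>2$, this remains true. It is known to fail for $p>4$, and no positive result was known for any $p>2$. We prove that it holds for $p=4$, with constant one, which settles the question. For $p>4$ we show that the best constant for Dirichlet polynomials of length $x$ is $\exp((\gamma_p+o(1))\log x/\log\log x)$, where $\gamma_p>0$ and $\gamma_p\to0$ as $p\downarrow4$.

## 1. Introduction

Let $m$ denote normalized Haar measure on a torus, and put $\langle f,\varphi\rangle=\int f\bar\varphi\,dm$. If $n=\prod_j\mathfrak p_j^{\alpha_j}$ is the prime factorization of $n$, write $z(n)=z^\alpha$ for $z\in\mathbb T^\infty$. The Bohr lift identifies a Dirichlet polynomial $D=\sum a_nn^{-s}$ with $f=\sum a_nz(n)$. The Hardy space $\mathcal H^1$ is the completion of the Dirichlet polynomials under $\|D\|_{\mathcal H^1}=\|f\|_{L^1(\mathbb T^\infty)}$.

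A sequence $\rho=(\rho_n)_{n\ge1}$ defines the *multiplicative Hankel matrix*
$$M_\rho=(\rho_{j\cdot k})_{j,k\ge1}.$$
In terms of the formal series $\varphi=\sum\rho_nz(n)=\sum c_\alpha z^\alpha$, this is the matrix $H_\varphi=(c_{\alpha+\beta})_{\alpha,\beta}$. Its complex conjugate is the matrix of the bilinear form $(g_1,g_2)\mapsto\langle g_1g_2,\varphi\rangle$ on $H^2$.

A *bounded symbol* for $M_\rho$ is a function $\psi\in L^\infty(\mathbb T^\infty)$ with $\langle\psi,z(n)\rangle=\rho_n$ for all $n$. We write $\|\cdot\|_{S_p}$ for the $\ell^p$ norm of the singular values and $\|\cdot\|_{S_\infty}$ for the operator norm.

### Previous results

In one variable every bounded Hankel matrix has a bounded symbol (Nehari [N]). On $\mathbb T^\infty$ the following was known.

- Helson [H] proved that every $M_\rho\in S_2$ has a bounded symbol.
- Ortega-Cerdà and Seip [OS] proved that some bounded $M_\rho$ has no bounded symbol.
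- Brevig and Perfekt [BP] asked for which $p>2$ Helson's theorem extends to $S_p$. They showed that it fails for $p>(1-\log\pi/\log4)^{-1}=5.738\ldots$
- Bampouras [B] recently showed that it fails for every $p>4$.

The whole range $2<p\le4$ remained open; see [B]. On the bidisc the answer is positive for every finite $p$ [BaP]. The infinite torus, however, requires an estimate independent of the dimension, and taking tensor powers shows that its constant must be exactly one [BP].

### New results

**Theorem 1.** *If $M_\rho\in S_4$, then every Dirichlet polynomial $D=\sum a_nn^{-s}$ satisfies*
$$\Big|\sum_n a_n\overline{\rho_n}\Big|\le\|M_\rho\|_{S_4}\,\|D\|_{\mathcal H^1}.\tag{1}$$
*Consequently $M_\rho$ has a bounded symbol $\psi$ with $\|\psi\|_\infty\le\|M_\rho\|_{S_4}$.*

Together with [B], this gives the complete answer:

> Every multiplicative Hankel matrix in $S_p$ has a bounded symbol if and only if $p\le4$.

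The dual statement strengthens Helson's inequality $\sum|a_n|^2/d(n)\le\|D\|_{\mathcal H^1}^2$, where $d(n)$ is the divisor function. That inequality is the same assertion with $S_2$ in place of $S_{4/3}$.

**Corollary 2.** *For every $D=\sum a_nn^{-s}\in\mathcal H^1$ there is a matrix $A$ with $\|A\|_{S_{4/3}}\le\|D\|_{\mathcal H^1}$ and $a_n=\sum_{jk=n}A_{j,k}$ for all $n$.*

We also quantify the failure above the threshold. Let $C_p(x)$ be the least constant such that
$$\Big|\sum_{n\le x}a_n\overline{\rho_n}\Big|\le C_p(x)\,\|M_\rho\|_{S_p}\Big\|\sum_{n\le x}a_nn^{-s}\Big\|_{\mathcal H^1}$$
for all $(a_n)$ and $\rho$. By Theorem 1, $C_p(x)=1$ for $p\le4$.

**Theorem 3.** *For $4<p\le\infty$ there is a constant $\gamma_p$ such that*
$$C_p(x)=\exp\Big((\gamma_p+o(1))\frac{\log x}{\log\log x}\Big),\qquad 0<\gamma_p\le\frac{p-4}{p-2}\cdot\frac{\log2}{4}.$$
*For $p=\infty$ the fraction $(p-4)/(p-2)$ is read as $1$.*

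For $p=\infty$, the sharp comparison of the $\mathcal H^2$ and $\mathcal H^1$ norms in [DP] would give only the exponent $\frac12\log2$, against $\frac14\log2$ here.

### Method

For Theorem 3 we follow the plan that Defant and Pérez [DP] used to compare $\mathcal H^p$ norms. One splits the variables of the Bohr lift into two groups, regards the polynomial as having coefficients that depend on the second group, and applies a dimension-free inequality to those coefficients. Sharpness is tested on powers of
$$Q_n=(z_1+\dots+z_n)/\sqrt n$$
by the central limit theorem. Section 5 uses their test polynomials, and Section 6 uses their splitting into small and large primes, which goes back to Konyagin and Queffélec.

For Theorem 1 we split off one variable at a time, as Helson did. This requires a new contractive inequality with vector coefficients, Proposition 6. We prove it by multiplying a vector-valued function by scalar functions until its mass concentrates at one point of the circle. There it is essentially scalar, and the one-variable Nehari theorem applies. This argument is inspired by Eldan's stochastic localization [E]. The conformal barycentre of Hersch and Douady–Earle [DE] ensures that nothing is lost in the process.

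## 2. Two facts about the $S_4$ norm

For $\varphi=\sum c_\beta z^\beta$ put $B^\alpha\varphi=\sum_\beta c_{\alpha+\beta}z^\beta$. In one variable, $B\varphi=(\varphi-\varphi(0))/z$. Explicit formulas for $S_4$ norms of Hankel forms, and the Möbius invariance of these forms, are classical themes; see for instance [Pe] and [P]. We prove what we need.

**Lemma 4.** *If $\varphi$ is holomorphic near the closed polydisc $\overline{\mathbb D}{}^d$, then*
$$\|H_\varphi\|_{S_4}^4=\sum_{\alpha\in\mathbb N_0^d}\|B^\alpha\varphi\|_{L^4(\mathbb T^d)}^4 .$$

*Proof.* The left side equals $\sum_{\beta,\gamma}|G_{\beta,\gamma}|^2$, where $G=H_\varphi H_\varphi^*$ has entries
$$G_{\beta,\gamma}=\sum_{\delta\in\mathbb N_0^d}c_{\beta+\delta}\overline{c_{\gamma+\delta}}.$$
Every pair $(\beta,\gamma)$ is uniquely of the form $(\alpha+\nu^+,\alpha+\nu^-)$ with $\alpha\in\mathbb N_0^d$ and $\nu\in\mathbb Z^d$. Here $\nu^\pm$ are the coordinatewise positive and negative parts of $\nu$. The entry $G_{\alpha+\nu^+,\alpha+\nu^-}$ is the $\nu$-th Fourier coefficient of $|B^\alpha\varphi|^2$. Now apply Parseval's identity for each $\alpha$. ∎

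Let $\mathcal A$ be the algebra of functions of one variable that are holomorphic near $\overline{\mathbb D}$. For $\varphi\in\mathcal A$ put $v(\varphi)=\|H_\varphi\|_{S_4}^4$. Lemma 4 gives
$$v(\varphi)=\int_{\mathbb T}|\varphi|^4\,dm+v(B\varphi).\tag{2}$$

**Lemma 5.** *If $\tau$ is an automorphism of $\mathbb D$ and $f,\varphi\in\mathcal A$, then*
$$\langle(f\circ\tau)\tau',B(\varphi\circ\tau)\rangle=\langle f,B\varphi\rangle,\qquad v(B(\varphi\circ\tau))=v(B\varphi).$$

*Proof.* We have $\langle f,B\varphi\rangle=\langle zf,\varphi\rangle=\frac1{2\pi i}\oint_{\mathbb T}f\bar\varphi\,dz$, so the first identity is a change of variables.

The map $Wg=(g\circ\tau)\sqrt{\tau'}$ is unitary on $H^2(\mathbb T)$. The first identity gives
$$\langle Wg_1\cdot Wg_2,B(\varphi\circ\tau)\rangle=\langle g_1g_2,B\varphi\rangle\qquad(g_1,g_2\in\mathcal A).$$
Hence the two Hankel forms have the same singular values. ∎

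## 3. A contractive inequality with vector coefficients

Let $\Omega$ be a $\sigma$-finite measure space, and let $u_1,\dots,u_N\in L^4(\Omega)$ be linearly independent. For $x,y\in\mathbb C^N$ put
$$Jy=\sum_jy_ju_j,\qquad (x,y)=\sum_jx_j\overline{y_j},\qquad |x|_*=\sup\{|(x,y)|:\|Jy\|_{L^4(\Omega)}\le1\}.$$
For $f,\varphi\in\mathcal A^N$ and $\omega\in\Omega$, put $\varphi_\omega=\sum_ju_j(\omega)\varphi_j\in\mathcal A$ and
$$V(\varphi)=\int_\Omega v(\varphi_\omega)\,d\omega,\qquad \langle f,\varphi\rangle=\int_{\mathbb T}(f,\varphi)\,dm,\qquad \|f\|_1=\int_{\mathbb T}|f|_*\,dm.$$
Then $V^{1/4}$ is a norm on $\mathcal A^N$. Denote the dual norm by
$$[f]=\sup\{|\langle f,\varphi\rangle|:\varphi\in\mathcal A^N,\ V(\varphi)\le1\}.$$

**Proposition 6.** *For every $f\in\mathcal A^N$ we have $[f]\le\|f\|_1$.*

For $w\in\mathbb D$ write
$$\tau_w(z)=\frac{w-z}{1-\bar wz},\qquad K_w(z)=-\tau_w'(z)=\frac{1-|w|^2}{(1-\bar wz)^2}.$$
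The map $\tau_w$ is an involution, and $P_w=|K_w|$ is the Poisson kernel on $\mathbb T$. For $u\in C(\mathbb T)$, $z\in\mathbb T$ and $0<r<1$,
$$\int u\circ\tau_w\,dm=\int uP_w\,dm,\qquad \int_{\mathbb T}P_{r\xi}(z)\,dm(\xi)=1.\tag{3}$$

**Lemma 7.** *Let $f\in\mathcal A^N$, and let $\tau,\sigma$ be automorphisms of $\mathbb D$.*

(a) *For $h\in\mathcal A$ and $x\in\mathbb C^N$ we have $[hx]\le\|hx\|_1$.*

(b) *We have $[f]\le C\|f\|_1$, where $C<\infty$ depends only on $u_1,\dots,u_N$.*

(c) *We have $[(f\circ\tau)\tau']=[f]$.*

(d) *For $0<r<1$,*
$$[f]^{4/3}\le\int_{\mathbb T}\big[(K_{r\xi}\circ\sigma)\,f\big]^{4/3}\,dm(\xi).$$

*Proof.* (a) Factor $h=g_1g_2$ with $g_1,g_2\in H^2$ and $\|g_1\|_2\|g_2\|_2=\|h\|_{L^1}$. The operator norm is at most the $S_4$ norm, so
$$|\langle h,\varphi_\omega\rangle|\le\|h\|_{L^1}\,v(\varphi_\omega)^{1/4}.$$
Let $y=\int\bar h\varphi\,dm\in\mathbb C^N$. Then $Jy(\omega)=\overline{\langle h,\varphi_\omega\rangle}$, and hence $\|Jy\|_{L^4}\le\|h\|_{L^1}V(\varphi)^{1/4}$. Since $\langle hx,\varphi\rangle=(x,y)$, this proves (a).

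(b) Expand $f$ in the standard basis, apply (a) to each term, and use the equivalence of norms on $\mathbb C^N$.

(c) Given $\varphi$, define $\tilde\varphi=B((z\varphi)\circ\tau)$ coordinatewise. Since $B(z\varphi)=\varphi$, Lemma 5 gives
$$V(\tilde\varphi)=V(\varphi),\qquad \langle(f\circ\tau)\tau',\tilde\varphi\rangle=\langle f,\varphi\rangle.$$
Thus $[f]\le[(f\circ\tau)\tau']$. The same argument with $\tau^{-1}$ gives the reverse inequality.

(d) By (2), (3) and Lemma 5,
$$v(\varphi_\omega\circ\tau_w)=\int|\varphi_\omega|^4P_w\,dm+v(B\varphi_\omega).$$
Put $w=r\xi$ and integrate in $\xi$ and $\omega$. This gives
$$\int V(\varphi\circ\tau_{r\xi})\,dm(\xi)=V(\varphi).$$
By (3) we also have
$$\int\langle f\circ\tau_{r\xi},\varphi\circ\tau_{r\xi}\rangle\,dm(\xi)=\langle f,\varphi\rangle.$$
Hölder's inequality therefore yields
$$|\langle f,\varphi\rangle|\le\int[f\circ\tau_{r\xi}]\,V(\varphi\circ\tau_{r\xi})^{1/4}\,dm(\xi)\le\Big(\int[f\circ\tau_{r\xi}]^{4/3}dm(\xi)\Big)^{3/4}V(\varphi)^{1/4}.$$
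Since $\tau_w$ is an involution, $f\circ\tau_w=((f\tau_w')\circ\tau_w)\tau_w'$. So (c) gives $[f\circ\tau_w]=[K_wf]$. This proves (d) when $\sigma$ is the identity.

In general, let $\tau=\sigma^{-1}$ and apply the case just proved to $(f\circ\tau)\tau'$. Since
$$K_w\cdot(f\circ\tau)\tau'=\big(((K_w\circ\sigma)f)\circ\tau\big)\tau',$$
applying (c) on both sides gives (d). ∎

**Lemma 8.** *Let $\mu$ be a probability measure on $\mathbb T$ without atoms, and let $b=\int z\,d\mu$. There is an automorphism $\sigma$ of $\mathbb D$ such that*
$$\int\sigma\,d\mu=0,\qquad\Big|\int z\,\overline{\sigma(z)}\,d\mu(z)\Big|\ge1-|b|.$$

*Proof.* If $|a|=1$ and $z\ne a$, then $(a-z)/(1-\bar az)=a$. By dominated convergence, the map $a\mapsto\int\tau_a\,d\mu$ extends continuously to $\overline{\mathbb D}$ and is the identity on $\mathbb T$. The disc does not retract onto the circle, so this map vanishes at some $a\in\mathbb D$.

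Take $\sigma=\tau_a$. On $\mathbb T$ we have $\bar\sigma=1/\sigma$, and therefore
$$\int z\bar\sigma\,d\mu=\int(z-a)\bar\sigma\,d\mu=-\int(1-\bar az)\,d\mu=-(1-\bar ab).$$
This has modulus at least $1-|b|$. ∎

### Proof of Proposition 6

Assume $f\neq0$. Dividing out the common zeros of its coordinates on $\mathbb T$, write $f=h_0g$, where $h_0$ is a scalar polynomial and $g\in\mathcal A^N$ does not vanish on $\mathbb T$. Let
$$\mathcal F=\{h\in\mathcal A:\|hg\|_1=1\}.$$
It suffices to show that $[hg]\le1$ for all $h\in\mathcal F$.

For $h\in\mathcal F$ define the probability measure $d\mu_h=|h|\,|g|_*\,dm$ and its mean $b(h)=\int z\,d\mu_h$. Fix $\eta>0$ and put
$$\Psi(h)=[hg]^{4/3}+\eta|b(h)|^2,\qquad\Lambda=\sup_{h\in\mathcal F}\Psi(h).$$
By Lemma 7(b), $\Lambda<\infty$. We shall prove that $\Lambda\le1+\eta$. Since $\eta$ is arbitrary, this gives the proposition.

**Step 1: one localization step.** Let $h\in\mathcal F$, $b=b(h)$ and $0<r\le\frac12$. Take $\sigma$ from Lemma 8 for the measure $\mu_h$. For $\xi\in\mathbb T$ define
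$$Z(\xi)=\int P_{r\xi}(\sigma(z))\,d\mu_h(z),\qquad Y(\xi)=\int z\,P_{r\xi}(\sigma(z))\,d\mu_h(z),\qquad h_\xi=\frac{(K_{r\xi}\circ\sigma)\,h}{Z(\xi)}.$$
Then $\frac13\le Z\le3$, $h_\xi\in\mathcal F$, and $b(h_\xi)=Y(\xi)/Z(\xi)$. Lemma 7(d), applied to $hg$, reads
$$[hg]^{4/3}\le\int Z(\xi)^{4/3}\,[h_\xi g]^{4/3}\,dm(\xi).\tag{4}$$

On $\mathbb T$ we have $P_{r\xi}\circ\sigma=\sum_{n\in\mathbb Z}r^{|n|}\xi^n\sigma^{-n}$. Together with Lemma 8 this gives
$$Z=1+O(r^2),\qquad\int Z\,dm=1,$$
$$Y=b+O(r),\qquad\widehat Y(0)=b,\qquad|\widehat Y(1)|\ge r(1-|b|).$$
All implied constants in this step are absolute. Taylor's formula gives $Z^{4/3}=1+\frac43(Z-1)+O(r^4)$, so
$$\int Z^{4/3}\,dm=1+O(r^4).\tag{5}$$
Similarly,
$$Z^{4/3}|b(h_\xi)|^2=Z^{-2/3}|Y|^2=|Y|^2-\tfrac23|b|^2(Z-1)+O(r^3).$$
Integrating and applying Bessel's inequality to $Y$, we get
$$\int Z^{4/3}|b(h_\xi)|^2\,dm(\xi)\ge|b|^2+r^2(1-|b|)^2-O(r^3).\tag{6}$$

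Combining (4) and (6) gives
$$\Psi(h)+\eta r^2(1-|b|)^2\le\int Z^{4/3}\,\Psi(h_\xi)\,dm(\xi)+O(\eta r^3).$$
Now use $\Psi(h_\xi)\le\Lambda$ and (5). We obtain
$$\Psi(h)+\eta r^2(1-|b(h)|)^2\le\Lambda+C'r^3,\tag{7}$$
where $C'$ does not depend on $h$ or $r$.

**Step 2: near-maximizers concentrate.** For $n\ge2$ choose $h_n\in\mathcal F$ with $\Psi(h_n)\ge\Lambda-n^{-3}$. Taking $r=1/n$ in (7) gives
$$(1-|b(h_n)|)^2\le\frac{1+C'}{\eta n}.$$
Passing to a subsequence, we may assume that $b(h_n)\to\zeta\in\mathbb T$. Then
$$\int|z-\zeta|^2\,d\mu_{h_n}=2-2\operatorname{Re}\big(\bar\zeta\, b(h_n)\big)\to0.$$
So $\mu_{h_n}$ converges weakly to the point mass at $\zeta$.

**Step 3: reduction to the scalar case.** The function $|g-g(\zeta)|_*/|g|_*$ is continuous on $\mathbb T$ and vanishes at $\zeta$. Hence
$$\varepsilon_n:=\|h_n(g-g(\zeta))\|_1=\int\frac{|g-g(\zeta)|_*}{|g|_*}\,d\mu_{h_n}\to0.$$
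By Lemma 7(a) and (b),
$$[h_ng]\le[h_ng(\zeta)]+C\varepsilon_n\le\|h_ng(\zeta)\|_1+C\varepsilon_n\le1+(1+C)\varepsilon_n.$$
Therefore $\Lambda=\lim\Psi(h_n)\le1+\eta$. ∎

## 4. Proofs of Theorem 1 and Corollary 2

We first show, by induction on $d$, that
$$|\langle f,\varphi\rangle|\le\|H_\varphi\|_{S_4}\|f\|_{L^1(\mathbb T^d)}\tag{8}$$
for all analytic polynomials $f,\varphi$ in $d$ variables. The case $d=0$ is trivial.

Assume (8) for $d$, and let $f,\varphi$ be polynomials in $(z,w)\in\mathbb T\times\mathbb T^d$. Let $E$ be the span of finitely many monomials in $w$, chosen to contain every $f(z,\cdot)$ and $\varphi(z,\cdot)$. Identify $E$ with $\mathbb C^N$ through coefficients, so that $f,\varphi\in\mathcal A^N$.

Give $\Omega=\mathbb N_0^d\times\mathbb T^d$ the product of counting measure and Haar measure, and define the injective linear map
$$Jy(\alpha,w)=(B^\alpha y)(w),\qquad y\in E.$$
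By Lemma 4, $\|Jy\|_{L^4(\Omega)}=\|H_y\|_{S_4}$. The induction hypothesis therefore says that $|x|_*\le\|x\|_{L^1(\mathbb T^d)}$ for $x\in E$. Lemma 4, in one variable and then in $d+1$ variables, also gives
$$V(\varphi)=\sum_{\alpha\in\mathbb N_0^d}\sum_{n\ge0}\|B^{(n,\alpha)}\varphi\|_{L^4(\mathbb T^{d+1})}^4=\|H_\varphi\|_{S_4}^4.$$
By Proposition 6,
$$|\langle f,\varphi\rangle|\le V(\varphi)^{1/4}\int_{\mathbb T}|f(z,\cdot)|_*\,dm(z)\le\|H_\varphi\|_{S_4}\|f\|_{L^1(\mathbb T^{d+1})}.$$
This completes the induction.

Now let $\varphi=\sum c_\alpha z^\alpha$ be any series with $H_\varphi\in S_4$, and let $f$ be a polynomial in the first $d$ variables. For $0<r<1$ put
$$\varphi_r=\sum_{\alpha\in\mathbb N_0^d}c_\alpha r^{|\alpha|}z^\alpha.$$
Then $H_{\varphi_r}=TH_\varphi T$ for a diagonal contraction $T$, so $\|H_{\varphi_r}\|_{S_4}\le\|H_\varphi\|_{S_4}$. The coefficients $c_\alpha$ are bounded. Hence the Hankel matrices of the Taylor polynomials of $\varphi_r$ converge to $H_{\varphi_r}$ in $S_2$, and so in $S_4$. Thus (8) holds for $\varphi_r$, and letting $r\to1$ proves (1).

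By the Hahn–Banach theorem, $f\mapsto\langle f,\varphi\rangle$ extends to a functional on $L^1(\mathbb T^\infty)$ of norm at most $\|M_\rho\|_{S_4}$. Writing this functional as $f\mapsto\int f\bar\psi\,dm$ gives the required symbol. ∎

*Proof of Corollary 2.* Consider the linear functional $M_\rho\mapsto\sum a_n\rho_n$, defined for finitely supported $\rho$. By (1), applied to $\bar\rho$ and to polynomials approximating $D$, its norm with respect to $S_4$ is at most $\|D\|_{\mathcal H^1}$. Extend it to $S_4$ with the same norm. The extension has the form $T\mapsto\sum A_{j,k}T_{j,k}$ on finitely supported matrices, with $\|A\|_{S_{4/3}}\le\|D\|_{\mathcal H^1}$. Now take $\rho$ to be the $n$-th unit vector. ∎

## 5. The exponent 4 is sharp

The next statement is due to Bampouras [B]. We include a short proof to keep the paper self-contained. Like his, it perturbs a perfect square, but it uses the polynomials $Q_n^k$ of [DP] and a cubic perturbation.

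**Proposition 9.** *For every $p>4$ there are polynomials $f,\varphi$ with $|\langle f,\varphi\rangle|>\|H_\varphi\|_{S_p}\|f\|_{L^1}$.*

We shall use twice that a $k$-homogeneous polynomial $\varphi=\sum c_\alpha z^\alpha$ satisfies
$$\|H_\varphi\|_{S_2}^2=\sum_\alpha|c_\alpha|^2\prod_j(\alpha_j+1)\le2^k\|\varphi\|_{L^2}^2.\tag{9}$$

*Proof.* We may assume $p<\infty$. For $0<t\le1$ put
$$F_t(w)=(1+w)^2+tw^3,\qquad\Delta_t(r)=\int_{\mathbb T}|F_t(r\xi)|\,dm(\xi)-1-r^2.$$
For $r\ne1$, the limit of $\Delta_t(r)/t$ as $t\to0$ is the mean of $\operatorname{Re}\big(w^3(1+\bar w)/(1+w)\big)$ over $|w|=r$. This mean equals
$$\operatorname{Re}\frac1{2\pi i}\oint_{|w|=r}\frac{w^2+r^2w}{1+w}\,dw=\begin{cases}0,&r<1,\\1-r^2,&r>1.\end{cases}$$
For complex $a\neq0$ and $c$ we have
$$0\le|a+c|-|a|-\frac{\operatorname{Re}(c\bar a)}{|a|}\le\frac{|c|^2}{2|a|}.$$
It follows that $|\Delta_t(r)|\le2t^2r^6$ for $r\le\frac12$. Trivially $|\Delta_t(r)|\le tr^3$ for all $r$. Thus
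$$|\Delta_t(r)|\le8t\min(r^6,r^3).\tag{10}$$
Put $I(t)=\int_0^\infty\Delta_t(r)\,4r^{-5}dr$. By dominated convergence,
$$\lim_{t\to0}\frac{I(t)}t=\int_1^\infty(1-r^2)\,4r^{-5}\,dr=-1.$$
Fix $t$ with $I(t)<0$.

For $k\ge4$ let
$$X=(2k)^{-k/2}Q_n^k,\qquad\lambda=\|X\|_{L^2}^2,\qquad\varphi=1+X,\qquad f=F_t(X).$$
By orthogonality, and since the distribution of $X$ is rotation invariant,
$$\langle f,\varphi\rangle=1+2\lambda,\qquad\|f\|_{L^1}=1+\lambda+\int\Delta_t(|X|)\,dm.$$

The nonzero part of $H_\varphi$ splits into two blocks. The block with indices of degree $0$ or $k$ has nonzero singular values $(\sqrt{1+4\lambda}\pm1)/2$, which are at most $1+\lambda$ and $\lambda$. The other block is a submatrix of $H_X$, so by (9) its $S_p$ norm is at most $(2^k\lambda)^{1/2}$. Hence
$$\|H_\varphi\|_{S_p}\le1+\lambda+\lambda^p+(2^k\lambda)^{p/2}.$$

Let $n\to\infty$. Then $Q_n$ converges in distribution to a standard complex Gaussian, and $\int|Q_n|^{2j}dm\le j!$ for all $j$. Therefore $\lambda\to\lambda_k:=k!/(2k)^k$ and
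$$\int\Delta_t(|X|)\,dm\to e^{-2k}I_k,\qquad I_k=\int_0^\infty\Delta_t(r)\,4r^{2/k-1}e^{-2k(r^{2/k}-1)}\,dr.$$
The weight in $I_k$ is at most $4r^{2/k-5}$ and tends to $4r^{-5}$ as $k\to\infty$. By (10) and dominated convergence, $I_k\to I(t)$.

Stirling's formula gives $\lambda_k=O(\sqrt k\,(2e)^{-k})$. So $\lambda_k^2$, $\lambda_k^p$ and, because $p>4$, also $(2^k\lambda_k)^{p/2}$ are $o(e^{-2k})$. Consequently, as $k\to\infty$,
$$\limsup_{n\to\infty}\Big(\|H_\varphi\|_{S_p}\|f\|_{L^1}-\langle f,\varphi\rangle\Big)\le e^{-2k}\big(I(t)+o(1)\big).$$
The right side is negative for large $k$. ∎

## 6. Proof of Theorem 3

Fix $4<p\le\infty$. For an analytic polynomial $f$ define the norm
$$W(f)=\sup\{|\langle f,\varphi\rangle|:\|H_\varphi\|_{S_p}\le1\}.$$
By passing to a submatrix, we may restrict the supremum to series $\varphi$ in the variables of $f$. We need two properties:
$$W(z^\alpha f)\le W(f),\qquad W(f^{\otimes\ell})\ge W(f)^\ell.\tag{11}$$
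Here $f^{\otimes\ell}$ is the product of $\ell$ copies of $f$ in disjoint sets of variables. The first holds because $\langle z^\alpha f,\varphi\rangle=\langle f,B^\alpha\varphi\rangle$ and $H_{B^\alpha\varphi}$ is a submatrix of $H_\varphi$. The second holds because $H_{\varphi^{\otimes\ell}}=H_\varphi^{\otimes\ell}$.

Define
$$\gamma_p=\sup_{\deg f\ge1}\frac1{\deg f}\log\frac{W(f)}{\|f\|_{L^1}}.$$
By Proposition 9, $\gamma_p>0$. Also $W(f)\le e^{\gamma_p\deg f}\|f\|_{L^1}$ for every nonzero polynomial, constants included.

**The bound for $\gamma_p$.** Let $f$ be $k$-homogeneous. The substitution $z\mapsto\xi z$, with $\xi\in\mathbb T$, multiplies $H_\varphi$ on both sides by a diagonal unitary. By averaging, replacing $\varphi$ by its $k$-homogeneous part does not increase $\|H_\varphi\|_{S_p}$. So in computing $W(f)$ we may take $\varphi$ to be $k$-homogeneous.

The coefficients of $\varphi$ form a column of $H_\varphi$, so (9) gives $\|H_\varphi\|_{S_2}\le2^{k/2}\|H_\varphi\|_{S_p}$. Put $\theta=\frac{p-4}{2(p-2)}$, so that $\frac14=\frac\theta2+\frac{1-\theta}p$. Hölder's inequality gives
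$$\|H_\varphi\|_{S_4}\le\|H_\varphi\|_{S_2}^\theta\|H_\varphi\|_{S_p}^{1-\theta}\le2^{k\theta/2}\|H_\varphi\|_{S_p}.$$
By Theorem 1, $W(f)\le2^{k\theta/2}\|f\|_{L^1}$.

Projections onto homogeneous parts are contractive in $L^1$. Hence every $f$ of degree $k$ satisfies $W(f)\le(k+1)2^{k\theta/2}\|f\|_{L^1}$. Apply this to $f^{\otimes\ell}$, use (11), take $\ell$-th roots and let $\ell\to\infty$. The factor $k+1$ disappears, and we get $\gamma_p\le\frac\theta2\log2$, as claimed.

**The upper estimate for $C_p(x)$.** Let $D=\sum_{n\le x}a_nn^{-s}$ and $y=\log x/(\log\log x)^3$. As in [DP], write
$$D=\sum_jj^{-s}D_j,$$
where $j\le x$ runs over the integers with no prime factor above $y$, and $D_j$ involves only primes above $y$. The number of such $j$ is at most
$$\Big(1+\frac{\log x}{\log2}\Big)^y=\exp\Big(O\Big(\frac{\log x}{(\log\log x)^2}\Big)\Big).$$
The Bohr lift of $D_j$ has degree at most $\log x/\log y$. It is a Fourier coefficient of the lift of $D$ with respect to the variables of the small primes, so $\|D_j\|_{\mathcal H^1}\le\|D\|_{\mathcal H^1}$. By (11),
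$$W(D)\le\sum_jW(D_j)\le\exp\Big((\gamma_p+o(1))\frac{\log x}{\log\log x}\Big)\|D\|_{\mathcal H^1}.$$

**The lower estimate for $C_p(x)$.** Fix $0<\varepsilon<1$ and a polynomial $f$ in $d$ variables, of degree $k\ge1$, with
$$W(f)\ge e^{(1-\varepsilon)\gamma_pk}\|f\|_{L^1}.$$
Let $\ell=\lfloor(1-\varepsilon)\log x/(k\log\log x)\rfloor$, and place $f^{\otimes\ell}$ on the first $\ell d$ primes. By Chebyshev's estimates, $\mathfrak p_{\ell d}=(\log x)^{1+o(1)}$. The corresponding Dirichlet polynomial therefore has length at most $\mathfrak p_{\ell d}^{\,\ell k}\le x$ for large $x$. By (11),
$$\log C_p(x)\ge(1-\varepsilon)\gamma_pk\ell=\big((1-\varepsilon)^2\gamma_p+o(1)\big)\frac{\log x}{\log\log x}.$$
Letting $\varepsilon\to0$ completes the proof. ∎

In particular $C_p(x)\to\infty$ for $p>4$. If every $M_\rho\in S_p$ had a bounded symbol, the uniform boundedness principle would give $\sup_xC_p(x)<\infty$. This recovers the theorem of [B], so both directions of the characterization $p\le4$ are proved here.
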